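\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathbb K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\GK}{GK}
\newcommand{\pf}{\noindent\underbar{Proof}. }
\newcommand{\epf}{~$\square$\medskip}

\begin{document}

\begin{center}
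{\large\bf QUADRILINEAR FORMS}\\[2mm]
{\large\bf AND THE ARTIN--SCHELTER CONJECTURE}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Regular graded algebras are conjectured to be noetherian domains. We consider the Koszul--Gorenstein algebras of global dimension 4 with Poincar\'e series $(1-t)^{-4}$, each of which is defined by a quadrilinear form $w$. We prove that such an algebra is a noetherian, Auslander regular, Cohen--Macaulay domain if its point variety is infinite and $w$ satisfies a rank condition. The rank condition is known to be necessary. The proof uses neither a classification nor normal elements. It rests on an inequality obtained by restricting possibly infinite free resolutions to a curve of point modules.
\end{abstract}

\tableofcontents

\section{Introduction}

By Theorem 11 of \cite{dv}, a Koszul--Gorenstein algebra of finite global dimension is defined by a preregular multilinear form. Those of polynomial growth are regular in the sense of Artin and Schelter \cite{as}, and they are meant to be the coordinate rings of noncommutative projective spaces. To deserve this name they should be noetherian domains, and moreover Auslander regular and Cohen--Macaulay. We refer to this expectation as the Artin--Schelter conjecture; see \cite{rog}.

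The conjecture holds in global dimension at most 3 \cite{atv1}, \cite{atv2}, \cite{lev}. There the algebra is a twisted homogeneous coordinate ring, or becomes one modulo a normal element. In global dimension 4 it is known that a noetherian regular algebra of Gelfand--Kirillov dimension 4 is a domain \cite{atv2}. Otherwise the conjecture has been checked family by family, starting with the Sklyanin algebras \cite{ss}. For instance, the recent computer classification of Ingalls \cite{ing} assumes that the algebra is a domain, and proves that the general member is a noetherian domain for 80 of the 91 families which it produces.

Our main result, Theorem \ref{main}, proves all parts of the conjecture for every quadratic regular algebra on four generators whose form is {\sl geometric} and whose point variety is infinite. Both hypotheses are conditions on the rank of a $6\times4$ matrix of linear forms. The first is the four-dimensional version of the nondegeneracy of \cite{atv1} and \cite{bp}, and by a theorem of Shelton and Vancliff \cite{sv} it follows from the conclusion. This is not the whole conjecture in dimension 4. We do not treat finite point varieties, and we do not prove that regularity alone makes the form geometric.

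The difficulty is that finitely generated modules are not known to have finite resolutions. We get around it by adapting the pairing of Eisenbud and Schreyer \cite{es} between Betti numbers and sheaves with natural cohomology. The sheaf is here a line bundle on a curve of point modules. Together with a count in the style of Golod and Shafarevich along this curve, the resulting inequality shows that finitely generated modules of linear growth have finite resolutions. A zero divisor would then produce a subspace $S\otimes\Hom(S,\A)$ of the algebra $\A$, and this subspace is too large. Our use of duality and multiplicities follows \cite{atv2}.

Section 2 states the theorem and separates two cases. Section 3 fixes the homological tools. The main case occupies Sections 4 to 8, and the other one is treated in Section 9. Section 10 discusses what is left open. The field $\K$ is algebraically closed of characteristic zero.

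\section{Quadrilinear forms and points}

In the whole paper $\A=T(V)/(R)$ is a quadratic Koszul algebra which is Gorenstein of global dimension 4, with Poincar\'e series $(1-t)^{-4}$. Thus $\A=\A(w,2)$ for a preregular quadrilinear form $w$ on $V^*$ \cite{dv}. The dual algebra $\A^!$ has components of dimensions $1,4,6,4,1$. It is Frobenius for the linear form $\omega$ given by $\omega(abcd)=w(a,b,c,d)$. We put $\cW_i=(\A^!_i)^*$.

\begin{definition}
The form $w$ is geometric if, for every nonzero $p\in V^*$, the mappings $q\mapsto w(p,q,\cdot,\cdot)$ and $q\mapsto w(q,p,\cdot,\cdot)$ have rank at least 3. The point variety is the reduced closed subset $X\subset\mathbb P^3$ of those $p$ for which the first mapping is not injective.
\end{definition}

These mappings are the multiplications $q\mapsto pq$ and $q\mapsto qp$ from $\A^!_1$ to $\A^!_2$.

\begin{theorem}\label{main}
If $w$ is geometric and $X$ is infinite, then $\A$ is a left and right noetherian domain which is Auslander regular and Cohen--Macaulay.
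\end{theorem}

From now on $w$ is geometric and $X$ is infinite.

\begin{lemma}\label{sigma}
There is an automorphism $\sigma$ of $X$ with $p\,\sigma(p)=0$. For $p\in X$, the left multiplications by the successive points $\sigma^n(p)$ form an exact complex of right $\A^!$-modules. The same holds for right multiplications.
\end{lemma}

\pf Left multiplication by $p$ on $\A^!_2$ is the transpose of right multiplication by $p$ on $\A^!_1$, so its kernel has dimension at most 3. If $pq=0$, this kernel contains $q\A^!_1$. Hence $q\in X$, and both multiplications by $p$ on $\A^!_1$ have rank exactly 3. The situation is symmetric in left and right. The kernels therefore define mutually inverse morphisms $\sigma^{\pm1}$ of $X$. The ranks in the complex are $1,3,3,1$, whence exactness.\epf

We denote by $\mu$ the Nakayama automorphism, so that
\begin{equation}\label{cy}
\RHom_{\A\otimes\A^{op}}(\A,\A\otimes\A)\simeq\A_\mu(4)[-4]
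\end{equation}
(see \cite{bm}). It acts linearly on $\mathbb P^3$, preserves $X$ and commutes with $\sigma$.

\begin{lemma}\label{cases}
At least one of the following holds.\\
$(a)$ There is a finite nonempty set $\cC$ of integral Gorenstein curves in $X$ which is permuted by $\sigma$ and $\mu$.\\
$(b)$ Some point of $X$ has a 3-dimensional Zariski tangent space.
\end{lemma}

\pf Assume that $(b)$ fails. Then $X\neq\mathbb P^3$, and every curve in $X$ is locally planar, hence Gorenstein. If $X$ has a component of dimension 1, take its orbit.

Otherwise let $S$ be a component of dimension 2. Its equation divides the maximal minors of the matrix of $q\mapsto pq$. If $S$ were a quartic, these minors would be proportional. Then $p\A^!_1$ would be a fixed 4-dimensional subspace of $\A^!_2$ for general $p$, which is absurd. So $\deg S\leq3$, and every automorphism of $S$ preserves $\cO_S(1)$; for a cubic this is because $\omega_S=\cO_S(-1)$. Suitable powers of $\sigma$ and $\mu$ thus preserve $S$ and act on $H^0(\cO_S(1))$ by commuting operators. A common eigenvector gives a periodic hyperplane section of $S$. Take the orbit of one of its components.\epf

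We assume $(a)$ in Sections 4 to 8.

\section{Homological conventions}

Modules are graded and bounded below, with finite-dimensional components, unless they are called $\mathbb Z$-graded. All statements apply to left and to right modules. We write $M\approx N$ if $M_{\geq n}\simeq N_{\geq n}$ for some $n$. We denote by $\tau M$ the sum of the finite-dimensional submodules of $M$, and we put
\[
\bar M=M/\tau M,\qquad \ell_n(M)=\dim M_n-2\dim M_{n-1}+\dim M_{n-2}.
\]
We also put $DM=\RHom(M,\A)$, $E^iM=\Ext^i(M,\A)$ and $M^*=E^0M$.

A module is {\sl perfect} if it has a finite resolution by finitely generated free modules. It then has a Hilbert polynomial. If its Gelfand--Kirillov dimension $\GK M$ is at most $s$, we denote by $e_s(M)\in\mathbb N$ the value at $t=1$ of $(1-t)^sP_M(t)$, where $P_M$ is the Poincar\'e series. A finitely generated module is {\sl small} if $\dim M_n=O(n)$, and {\sl bounded} if $\dim M_n=O(1)$.

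The following facts require no chain condition.

\medskip\noindent(H1) Up to a shift of degrees, $\Ext^i(\K,M)\simeq\Tor_{4-i}(\K,M)$. So $\pd M\leq3$ if and only if $\tau M=0$. If $M$ is perfect, its socle is finite-dimensional, and hence so are $\tau M$ and $E^4M$.

\medskip\noindent(H2) If $M$ is an increasing union of modules on which $E^0,\dots,E^s$ vanish, then these functors vanish on $M$, by the Milnor sequence. In particular $E^i(\tau M)=0$ for $i\leq3$.

\medskip\noindent(H3) If $M$ is perfect, $q\leq2$ and $E^iM=0$ for $i<q$, then $\pd E^qM\leq2$. Indeed, in degree $q$ of the dual resolution, the cocycles have projective dimension at most 2 and the coboundaries at most 1.

\medskip\noindent(H4) The functor $D$ is a duality on perfect complexes. For $M$ perfect there is a spectral sequence $E_2^{p,-q}=E^pE^qM\Rightarrow M$, and
\begin{equation}\label{euler}
\sum_i(-1)^iP_{E^iM}(t)=t^{-4}P_M(t^{-1}),
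\end{equation}
where the right-hand side is a rational function expanded at 0. If all the $E^iM$ are perfect with $\GK\leq s$, this gives
\begin{equation}\label{mult}
e_s(M)=\sum_i(-1)^{i+s}e_s(E^iM).
\end{equation}

For $\A$ noetherian, Auslander regularity and the Cohen--Macaulay property both follow from the next statement about finitely generated modules:
\begin{equation}\label{star}
\GK E^iM\leq4-i\ \mbox{ for all } i,\qquad E^iM=0\ \mbox{ for } i<4-\GK M .
\end{equation}
Indeed, (\ref{euler}) and (\ref{star}) show that the grade of a nonzero $M$ is $4-\GK M$. So every submodule of $E^iM$ has grade at least $i$.

\section{Restriction to a curve}

Let $C\in\cC$. Define line bundles on $C$, for $n\in\mathbb Z$, by
\[
\cP_0=\cO_C,\qquad \cP_{n+1}=\cP_n\otimes(\sigma^n)^*\cO(1),\qquad \cQ_n=\cP_{-n}^{-1}.
\]
Then $\cP=\oplus\cP_n$ is a sheaf of $\mathbb Z$-graded right $\A$-modules, and its dual $\cQ=\oplus\cQ_n$ is a sheaf of $\mathbb Z$-graded left $\A$-modules. Their fibres at $p\in C$ are denoted by $P_p$ and $Q_p$. The truncations of these fibres are called point modules.

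By Lemma \ref{sigma}, the Koszul complexes $\cP\otimes\cW_\bullet$ and $\cW_\bullet\otimes\cQ$ are exact. So $\deg\cP_n$ is a polynomial in $n$. Its first difference is periodic, hence $\deg\cP_n=dn$ with $d=\deg C$.

For a left module $M$ and a coherent sheaf $\cY$ on $C$ we put
\[
T_i^C(M)=\Tor^\A_i(\cP,M)_0,\qquad \Gamma_C(\cY)=\bigoplus_{n\geq0}H^0(\cY\otimes\cQ_n).
\]
We often omit $C$. The $T_iM$ are quasi-coherent sheaves, they vanish if $M=\tau M$, and $T_0(\A(-j))=\cP_{-j}$. There are natural mappings $M_n\to H^0(T_0M\otimes\cQ_n)$. The space of homomorphisms $M\to Q_p$ is dual to the fibre of $T_0M$ at $p$.

For right modules we exchange $\cP$ and $\cQ$. Thus $T_0(F^*)$ is the dual bundle of $T_0F$ when $F$ is finitely generated and free.

The next lemma is a variant of results of \cite{av} and \cite{ast}.

\begin{lemma}\label{curve}
$(i)$ The module $\Gamma(\cY)$ is perfect and small.\\
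$(ii)$ Let $M$ be generated in degrees $\leq n_0$ and let $\cY$ be a quotient of $T_0M$. For $n\geq n_0$, the image of $M_n$ in $H^0(\cY\otimes\cQ_n)$ has dimension at least $\min(\len\cY,n-n_0+1)$, and at least $(n-n_0+1)\rk\cY$.\\
$(iii)$ Every submodule of $\Gamma(\cY)$ coincides in large degrees with $\Gamma(\cY')$ for some subsheaf $\cY'$. So $\Gamma(\cY)$ is noetherian.\\
$(iv)$ There are an integer $\kappa\geq1$ and a functorial submodule $M^\flat\subset M$ with the following properties. If $M$ is generated in degrees $\leq n_0$, then $M^\flat$ is generated in degrees $\leq n_0+\kappa$. The natural mapping kills $M^\flat$ and induces $M/M^\flat\approx\Gamma(T_0M)$.\\
$(v)$ One has $T_0\Gamma(\cY)=\cY$.
\end{lemma}

\pf $(i)$ The exact complex $\cW_\bullet\otimes\cY\otimes\cQ$ stays exact on global sections in large degrees. So $\Tor(\K,\Gamma(\cY))$ is finite-dimensional.

$(ii)$ The image $U_n$ generates $\cY\otimes\cQ_n$, and $U_{n+1}=VU_n$. Choose $v\in V$ acting injectively on $\cY\otimes\cQ_n$. If $U_{n+1}=vU_n$, then $U_n$ is stable under the functions $v'/v$, which generate the ring of the affine curve $v\neq0$. In that case $\dim U_n=\len\cY$. This proves the first bound. For the second, apply the first to each of $\rk\cY$ generically independent elements of $U_{n_0}$.

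$(iii)$ We first show that
\begin{equation}\label{onto}
\A_i\longrightarrow H^0(\cP_{-j}\otimes\cQ_{j+i})
\end{equation}
is onto for large $i$. After changing $C$ we may take $j=0$. Let $\sigma^mC=C$. Let $\tilde B=\oplus_iH^0(\cQ_{mi})$ be the twisted homogeneous coordinate ring, and $B\subset\tilde B$ the image of $\oplus_i\A_{mi}$.

The domain $B$ has polynomial growth, so it is Ore. Its graded quotient ring contains $\tilde B$, since $V$ embeds $C$. By $(i)$, $\tilde B$ is a finitely generated right $B$-module, so $b\tilde B\subset B$ for some homogeneous $b\neq0$. Hence $B$ contains all the sections which vanish on a certain finite subscheme. By $(ii)$ it maps onto the sections over this subscheme in large degrees. So $B=\tilde B$ in large degrees, and (\ref{onto}) follows by $(i)$.

Now let $N\subset\Gamma(\cY)$. The images of $N_j\otimes\cP_{-j}$ in $\cY$ increase with $j$ and stabilize at some $\cY'$. By (\ref{onto}) and Serre vanishing, $N$ agrees with $\Gamma(\cY')$ in large degrees.

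$(iv)$ The kernels of (\ref{onto}) form a left ideal $\mathfrak a_j$. It depends periodically on $j$, and it is finitely generated by $(i)$. Let $\kappa$ bound the degrees of generators for all $j$ and all $C\in\cC$. Put $M^\flat=\sum_j\mathfrak a_jM_j$. Since $\mathfrak a_{j+i}\A_i\subset\mathfrak a_j$, it suffices to apply the $\mathfrak a_j$ to generators of $M$.

The functor $M\mapsto M/M^\flat$ is right exact, and the last assertion of $(iv)$ holds for finitely generated free modules. Write a finitely generated $M$ as a quotient of such a module $F$. Since $F/F^\flat$ and $T_0F$ are noetherian, finitely many relations of $M$ suffice to present both $M/M^\flat$ and $T_0M$. Serre vanishing concludes.

$(v)$ The composite $\Gamma(\cY)\to\Gamma(T_0\Gamma(\cY))\to\Gamma(\cY)$ is the identity, and the first arrow is onto in large degrees by $(iv)$.\epf

Let $\cS$ be the class of finite iterated extensions of modules $M\approx\Gamma_C(\cY)$, with $C\in\cC$. It contains the finite-dimensional modules and is closed under subquotients. Its members are perfect and small. We denote by $M^\cS$ the sum of the submodules of $M$ which lie in $\cS$. Since members of $\cS$ are finitely presented, $(M/M^\cS)^\cS=0$.

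\begin{lemma}\label{dual}
There is a permutation $C\mapsto C'$ of $\cC$ such that the following hold.\\
$(i)$ One has $T_i=0$ for $i\geq3$. In particular $T_2$ is left exact.\\
$(ii)$ The sheaf $T_2^{C'}\Gamma_C(\cY)$ has the same rank and the same length as $\cY$.\\
$(iii)$ If $T_2^{C'}M\neq0$, then $M$ has a submodule $N\approx\Gamma_C(\cY)$ with $\cY\neq0$.\\
$(iv)$ For $M\in\cS$ one has $E^0M=E^1M=0$, and all the $E^iM$ have at most linear growth. For a point module $Q$ on a curve of $\cC$, $DQ[3]$ is again a point module.
\end{lemma}

\pf Let $Y=R\Gamma(C,\cY\otimes\cQ)$. It is a bounded complex of $\mathbb Z$-graded modules with $\K\otimes^LY=0$. Hence $\RHom(Y,\K)=0$. Since $M$ is the inverse limit of its finite-dimensional quotients, $\RHom(Y,M)=0$.

By the Koszul bimodule resolution, $\RHom(Y,M)_0$ is computed by the complex with terms $\prod_j\Hom_\K(\cW_i\otimes Y_j,M_{i+j})$. Replacing products by sums gives a subcomplex. By (\ref{cy}) this subcomplex computes the degree 0 part of $Y^\vee\otimes^L\A_\mu(4)\otimes^LM[-4]$, where $Y^\vee$ is the graded $\K$-dual. The quotient complex computes $\varinjlim_j\RHom(Y_{\geq j},M)_0$. Therefore
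\begin{equation}\label{serre}
\varinjlim_j\RHom(\Gamma_C(\cY)_{\geq j},M)_0\simeq\bigl(Y^\vee\otimes^L\A_\mu(4)\otimes^LM\bigr)_0[-3].
\end{equation}
Taking $M=\A(n)$, we get a natural mapping from $(E^i\Gamma(\cY))_n$ to the dual of $H^{3-i}(\cY\otimes\cQ_{-n-4})$. It is bijective for $i\leq2$ and injective for $i=3$. This gives $(iv)$.

Now let $\cY$ be invertible. By Serre duality, $Y^\vee=R\Gamma(\cP\otimes\omega_C\otimes\cY^{-1})[1]$. Up to a line bundle, $\cP\otimes\A_\mu(4)$ is the family attached to the curve $C'\simeq C$ obtained by applying $\sigma^4$ and $\mu$. So there is a fixed line bundle $\mathcal M$ such that the right side of (\ref{serre}) is the hypercohomology of $\mathcal M\otimes\cY^{-1}\otimes(\cP'\otimes^LM)_0[-2]$, where $\cP'$ is the family on $C'$.

The left side has no cohomology in negative degrees, whatever $\cY$ is. This proves $(i)$, and shows that
\[
H^0(\mathcal M\otimes\cY^{-1}\otimes T_2^{C'}M)\simeq\varinjlim_j\Hom(\Gamma_C(\cY)_{\geq j},M)_0 .
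\]
Now $(iii)$ follows from Lemma \ref{curve}$(iii)$. For $M=\Gamma_C(\cY_1)$, the right side is $\Hom(\cY,\cY_1)$ by Lemma \ref{curve}$(v)$. Letting $\cY$ vary gives $(ii)$.\epf

\section{An inequality for infinite resolutions}

Fix $C\in\cC$ and a line bundle $\theta$ on $C$ with $H^0(\theta)=H^1(\theta)=0$. Put
\[
\cN_n=\theta\otimes\cQ_{n+1},\qquad \lambda_n(\cF)=\frac1d\,\chi(\cF\otimes\cN_n)
\]
for $\cF$ coherent. Thus $\lambda_n(\cF)$ is additive in $\cF$, and affine in $n$ with slope $\rk\cF$. The bundle $\cP_{-j}\otimes\cN_n$ either contains $\theta$ or is contained in it. Hence
\begin{equation}\label{h0}
\dim H^0(\cP_{-j}\otimes\cN_n)=d\max(n-j+1,0)=d\,\ell_n(\A(-j)).
\end{equation}
Let $\beta_n(K)$ be the number of minimal generators of $K$ of degree $n$.

\begin{proposition}\label{ineq}
Let $\pd K\leq2$, $T_2K=0$, and let $T_1K$ be coherent. Let $G\to K$ be a homomorphism with $G$ finitely generated and free, and let $\cF$ be the image of $T_0G$ in $T_0K$. Then for large $n$
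\begin{equation}\label{key}
\ell_n(K)\geq\lambda_n(\cF)-\lambda_n(T_1K)+\beta_n(K).
\end{equation}
If $T_1K=0$, then $\ell_n(K)\geq0$ for all $n$, and $\ell_n(K)\geq\lambda_n(\cF)$ whenever $H^0(T_0G\otimes\cN_n)\to H^0(\cF\otimes\cN_n)$ is onto.
\end{proposition}

\pf Let $0\to F_2\to F_1\to F_0$ be the minimal resolution of $K$. The $F_i$ may have infinite rank. The spaces $H_i=H^0(T_0F_i\otimes\cN_n)$ involve only the generators of degree $\leq n$. They form a finite-dimensional complex, whose Euler characteristic is $d\,\ell_n(K)$ by (\ref{h0}).

Since $T_2K=0$, the mapping $H_2\to H_1$ is injective and the middle homology embeds in $H^0(T_1K\otimes\cN_n)$. The latter space has dimension $d\lambda_n(T_1K)$ for large $n$. The cokernel of $H_1\to H_0$ maps to $H^0(T_0K\otimes\cN_n)$. Under the stated surjectivity, which holds for large $n$, its image contains $H^0(\cF\otimes\cN_n)$. This proves the last two assertions.

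By minimality, the image of $H_1$ lies in the part of $H_0$ which comes from generators of degree $<n$. For large $n$ this part already accounts for $H^0(\cF\otimes\cN_n)$. The generators of degree $n$ add $d\beta_n(K)$ to the dimension of the cokernel, whence (\ref{key}).\epf

In particular,
\begin{equation}\label{convex}
K\neq0,\ \ \pd K\leq2,\ \ T_1K=T_2K=0\quad\Longrightarrow\quad\dim K_n\geq n-O(1).
\end{equation}

Put $r_C(M)=\sum(-1)^i\rk T_iM$ when these ranks are finite. If the $T_iM$ are coherent and $r_C(M)=0$, put $c_C(M)=\sum(-1)^i\lambda_n(T_iM)$. This number lies in $d^{-1}\mathbb Z$ and does not depend on $n$. Both invariants are additive. For $M$ perfect one has $\sum(-1)^i\lambda_n(T_iM)=\ell_n(M)$ for large $n$. So both invariants vanish on perfect small modules.

\begin{proposition}\label{rc}
Let $M$ be finitely generated with $T_2M$ coherent.\\
$(i)$ The number $r_C(M)$ is defined and nonnegative.\\
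$(ii)$ If $r_C(M)=0$, then $c_C(M)$ is defined and nonnegative, and $\dim\bar M_n=O(n^2)$.\\
$(iii)$ If moreover $c_C(M)=0$, then $M$ is perfect and small.
\end{proposition}

\pf Write $\bar M=F/K$ with $F$ finitely generated and free. Then $\pd K\leq2$, $T_2K=0$ and $T_1K=T_2M$. For each $\cF$ as above and large $n$,
\[
\ell_n(\bar M)\leq\lambda_n(T_0F)+\lambda_n(T_2M)-\lambda_n(\cF)-\beta_n(K).
\]
A nonnegative sequence of integers cannot have second differences which are eventually negative. So $\lambda_n(\cF)\leq\lambda_n(T_0F)+\lambda_n(T_2M)$ for large $n$. The subsheaves $\cF$ exhaust $T_0K$, and comparison of slopes gives $(i)$.

Let $r_C(M)=0$. Then the $\cF$ of maximal rank have bounded Euler characteristic, so $T_0K$ is coherent, and so is $T_1M$. Taking $\cF=T_0K$, we obtain $c_C(M)\geq0$ and
\[
\ell_n(\bar M)\leq c_C(M)-\beta_n(K)\qquad(n\gg0).
\]
This gives $(ii)$.

Let also $c_C(M)=0$. The first differences of $\dim\bar M_n$ are eventually nonincreasing, so they stay nonnegative and become constant. Hence $\ell_n(\bar M)=\beta_n(K)=0$ for large $n$. So $\bar M$ is small and $K$ is finitely generated.

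Let $\Omega$ be the first syzygy of $K$. Then $T_1\Omega=T_2\Omega=0$, the sheaf $T_0\Omega$ is coherent, and $\ell_n(\Omega)=\lambda_n(T_0\Omega)$ for large $n$ by additivity. By (\ref{key}), $\Omega$ is finitely generated. Its syzygy is free, and has finite rank because $(1-t)^4P_{\bar M}(t)$ is a Laurent polynomial. Thus $\bar M$ is perfect. It follows that $\tau M$ is finitely generated, hence finite-dimensional.\epf

\section{Modules of linear growth}

Let $M$ be generated in degrees $\leq n_0$, with $T_2^CM=0$ for every $C\in\cC$. Its submodules then have the same vanishing property. Choose $C_0\in\cC$ and put
\[
C_{k+1}=C_k',\qquad M^{(0)}=M,\qquad M^{(k+1)}=(M^{(k)})^\flat,\qquad \cY_k=T_0^{C_k}(M^{(k)}),
\]
where $\flat$ refers to $C_k$. The module $M^{(k)}$ is generated in degrees $\leq n_0+\kappa k$. Below, $\delta$ denotes some positive constant, and lengths may be infinite.

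\begin{lemma}\label{gs}
With $\cY_{-1}=0$, one has $\rk\cY_k\geq\rk\cY_{k-1}+r_{C_k}(M)$. Moreover:\\
$(i)$ If $r_{C_0}(M)>0$, then $\dim M_n\geq\delta n^3$ for large $n$.\\
$(ii)$ Either $M$ is perfect and small, or $\len\cY_k\geq k+1$ for all $k$ and $\dim M_n\geq\delta n^2$ for large $n$.\\
$(iii)$ If $M$ is small, then $\len\cY_k\leq\kappa e_2(M)$ for all $k$.
\end{lemma}

\pf Since $M/M^{(k)}\in\cS$, the modules $M$ and $M^{(k)}$ have the same invariants $r$ and $c$. The long exact sequence gives an injection
\[
T_2^{C_k}\Gamma_{C_{k-1}}(\cY_{k-1})\hookrightarrow T_1^{C_k}(M^{(k)}).
\]
By Lemma \ref{dual}$(ii)$, the rank and the length of the target are at least those of $\cY_{k-1}$. This gives the inequality on ranks. If $\cY_k$ has finite length, then $r_{C_k}(M)=0$, and it also gives
\[
\len\cY_k\geq\len\cY_{k-1}+(\deg C_k)\,c_{C_k}(M).
\]
So the lengths never decrease. By Proposition \ref{rc}, they increase strictly while finite, unless $M$ is perfect and small.

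Now bound the dimension of each $(M^{(k)}/M^{(k+1)})_n$ from below by Lemma \ref{curve}$(ii)$, and sum over $k\leq(n-n_0)/\kappa$. Since the sequence $C_k$ is periodic, this gives $(i)$. It also gives $(ii)$. If $\len\cY_k\geq l$ for some $k$, it gives $\dim M_n\geq ln/\kappa-O(1)$, whence $(iii)$.\epf

\begin{theorem}\label{small}
Let $M$ be finitely generated.\\
$(i)$ If $M$ is small, it is perfect and noetherian.\\
$(ii)$ Consider the submodules $N$ obtained from $M$ by repeatedly taking kernels of homomorphisms to modules $Q_p$, with $p$ on a curve of $\cC$. If the lengths of all the $T_0^CN$ have a common finite bound, then $M$ is small.\\
$(iii)$ If $T_0^CM=0$ for all $C$, then $M$ is small and $T_i^CM=0$ for all $i$ and $C$.
\end{theorem}

\pf By Lemma \ref{dual}$(iii)$, Lemma \ref{gs} applies to $M'=M/M^\cS$. If $M'$ is perfect and small, then $M^\cS$ is finitely generated. So $M^\cS\in\cS$, and $M$ is perfect and small.

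In case $(i)$, Lemma \ref{gs}$(ii)$ shows that $M'$ is perfect. Every quotient of $M$ is small too, hence finitely presented, so $M$ is noetherian.

In case $(ii)$ we argue by induction on $k$. The inverse image of $M'^{(k)}$ in $M$ has finite codimension in one of the submodules $N$. So $\cY_k$ is a quotient of $T_0^{C_k}N$, and a composition series of $\cY_k$ gives the next step. The lengths of the $\cY_k$ are thus bounded, and Lemma \ref{gs}$(ii)$ applies again.

In case $(iii)$, $M$ is small by $(ii)$. We have $T_0M'=T_2M'=0$ and $r(M')=c(M')=0$, so $T_1M'=0$. Hence $T_0^C(M^\cS)=0$ for all $C$. Then $M^\cS$ has no quotient $N\approx\Gamma_C(\cY)$ with $\cY\neq0$, so it is finite-dimensional.\epf

A finitely generated module satisfying the hypothesis of $(iii)$ will be said to {\sl avoid} $\cC$. We note one consequence of $(i)$. If the cohomology of a perfect complex has at most linear growth, then it is small. Indeed the top cohomology is finitely generated, hence perfect, and one proceeds by truncation.

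\section{Absence of zero divisors}

We call a bounded module $P\neq0$ {\sl simple} if $\tau P=0$ and all its nonzero submodules have finite codimension. Every bounded module has a finite filtration with simple or finite-dimensional factors. A simple module either avoids $\cC$, or maps injectively to some $Q_p$. In the second case it is a point module, of projective dimension 3.

\begin{lemma}\label{nopoint}
A perfect module $N$ with $\pd N\leq2$ has no nonzero bounded submodule.
\end{lemma}

\pf Otherwise $N$ has a simple submodule $P$. Since $N/P$ is perfect, a finite-dimensional enlargement of $P$ achieves $\tau(N/P)=0$. Then $\pd P\leq2$, so $P$ avoids $\cC$. This contradicts (\ref{convex}).\epf

\begin{lemma}\label{points}
If $P$ is bounded, then $E^0P=E^1P=0$.
\end{lemma}

\pf Lemma \ref{nopoint} gives $E^0P=0$. We first prove the following claim: {\sl if $P\neq0$ is bounded, avoids $\cC$ and has $\tau P=0$, then $E^3P$ avoids $\cC$, is infinite-dimensional and is bounded.}

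The functor $T_0$ turns the minimal resolution of $P$ into an exact complex of bundles. The dual complex is exact too, so $E^3P$ avoids $\cC$.

A nonsplit extension $P_1$ of a shift of $\K$ by $P$ has $\tau P_1=0$, and $E^3P_1$ has codimension 1 in $E^3P$. If $E^3P$ were finite-dimensional, repeating this would end in a bounded module of projective dimension at most 2. Lemma \ref{nopoint} forbids this.

For boundedness put $W^j=E^3(P_{\geq j})$. For large $j$ the resolution of $P_{\geq j}$ is linear. Its dual $G_3\to G_2\to G_1\to G_0$ has $G_i$ generated in degree $i-j-3$, and it presents $W^j$. From the exact sequences
\[
0\to W^j\to W^{j+1}\to E^4(P_j)\to0
\]
we see that the $W^j$ are the truncations of one $\mathbb Z$-graded module $W$, which contains $E^3P$.

Write $\bar W^j=G_0/K$. Since $W^j$ avoids $\cC$, we have $T_1K=T_2K=0$ and $T_0K=T_0G_0$. The complex $T_0G_\bullet$ is exact, and $H^1(T_0G_2\otimes\cN_n)=0$ for $n\geq-j-2$. So $H^0(T_0G_1\otimes\cN_n)\to H^0(T_0G_0\otimes\cN_n)$ is onto for these $n$. Proposition \ref{ineq} gives $\ell_n(\bar W^j)\leq0$ for these $n$. Letting $j$ grow, we find that $\dim\bar W_n$ is a nonnegative concave function on all of $\mathbb Z$. It is therefore constant. As $\tau W^j$ is finite-dimensional, the claim follows.

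To prove $E^1P=0$ we may assume that $P$ is simple. By Lemma \ref{dual}$(iv)$ we may also assume that it avoids $\cC$. Put $U=\overline{E^3P}$. The claim, used twice, shows that $U\neq0$ and that $E^3U$ is bounded.

The nonzero morphism $DP\to U[-3]$ dualizes to a nonzero morphism $DU[3]\to P$. This factors through the top cohomology $E^3U$. Its image $P'$ has finite codimension in $P$, and its kernel is bounded. Hence $E^1P=E^1P'\subset E^1E^3U$. The last module is zero, since no differential of the spectral sequence (H4) for $U$ enters or leaves it.\epf

\begin{lemma}\label{tensor}
Let $S$ be finitely generated. Assume that $E^0(S/S')=E^1(S/S')=0$ for every nonzero cyclic submodule $S'$. Then the evaluation $S\otimes_\K S^*\to\A$ is injective.
\end{lemma}

\pf Suppose not. Take linearly independent homogeneous $f_1,\dots,f_s\in S^*$, of degrees $d_i$, such that $\oplus S(-d_i)\to\A$ has a nonzero kernel, with $s$ minimal. The hypothesis on $E^0$ gives $s\geq2$.

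Let $K$ be a nonzero cyclic submodule of the kernel. By minimality the projections $\pi_i:K\to S(-d_i)$ are injective. So the $\pi_i^*:S^*(d_i)\to K^*$ are bijective. Since $S^*$ is nonzero and bounded below, all the $d_i$ are equal.

Let $\alpha$ be an eigenvalue of $(\pi_1^*)^{-1}\pi_2^*$. Then $(\pi_2-\alpha\pi_1)^*$ is not bijective, so $\pi_2-\alpha\pi_1$ is not injective. Its kernel gives a relation for $f_1+\alpha f_2,f_3,\dots,f_s$. This contradicts the minimality of $s$.\epf

\begin{proposition}\label{e0}
If $Z$ is small, then $E^0Z=0$.
\end{proposition}

\pf Otherwise choose a nonzero small left ideal $S$ with $e_2(S)$ minimal. Then $e_2(S)\geq1$ by Lemma \ref{nopoint}, and the proper quotients of $S$ are bounded. By Lemmas \ref{points} and \ref{tensor}, $S\otimes S^*$ is isomorphic to an ideal $I$ of $\A$.

The nonzero module $S^*$ is the kernel of a mapping of free modules, so (\ref{convex}) applies to it. Thus $\dim I_n\geq n^3/6-O(n^2)$, that is,
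\begin{equation}\label{thin}
\dim(\A/I)_n=O(n^2).
\end{equation}

Now apply the construction of Section 6 to $M=\A$. It gives $\rk\cY_k\geq k+1$. Let $\cY'_k$ be $\cY_k$ modulo its torsion subsheaf, and $\pi_k:\A^{(k)}\to\Gamma_{C_k}(\cY'_k)$ the natural mapping. It kills $\A^{(k+1)}$.

Every homomorphism $S(-j)\to\A$ sends $S(-j)^{(k+1)}$ into $\A^{(k+1)}$. By Lemma \ref{gs}$(iii)$, the quotient $S(-j)/S(-j)^{(k+1)}$ is bounded. So the image of $I$ in $\A/\A^{(k+1)}$ is a sum of bounded modules. But $\Gamma_{C_k}(\cY'_k)$ has no nonzero bounded submodule, so $\pi_k$ kills $I\cap\A^{(k)}$. By Lemma \ref{curve}$(ii)$,
\[
\dim(\A/I)_n\geq\sum_{0\leq k\leq n/\kappa}(k+1)(n-\kappa k+1).
\]
The right side grows like $n^3$, contrary to (\ref{thin}).\epf

\begin{lemma}\label{dsmall}
If $Z$ is small, then all the $E^iZ$ are small.
\end{lemma}

\pf It suffices to prove linear growth. By Lemma \ref{dual}$(iv)$ we may assume $Z^\cS=0$. Then $\pd Z\leq3$ and $T_2Z=0$. By Lemma \ref{gs}$(iii)$, the sheaves $T_0Z$ and $T_1Z$ have the same length, which is at most $\kappa e_2(Z)$.

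Apply $T_0$ to the dual resolution of $Z$. Since $C$ is Gorenstein, the resulting complex has cohomology in degrees 1 and 2 only, of this same length. Hence $E^3Z$ avoids $\cC$, and in particular is perfect. It follows that $E^2Z$ is finitely generated and that
\begin{equation}\label{bez}
\len T_0^C(E^2Z)\leq\kappa e_2(Z)\qquad(C\in\cC).
\end{equation}

Let $f:E^2Z\to P_p$ be nonzero, with $p$ on a curve of $\cC$. We show that its kernel is $E^2Z_1$ for a small module $Z_1$ with $Z_1^\cS=0$ and $e_2(Z_1)=e_2(Z)$.

Since $E^3Z$ avoids $\cC$, one has $\RHom(E^3Z,P_p)_0=0$. So $f$ extends to a morphism $DZ\to P_p[-2]$. As $DZ$ is perfect, this factors through $P[-2]$ for a truncation $P$ of $P_p$. By Lemma \ref{dual}$(iv)$, $Q=DP[3]$ is a point module. Dualizing gives an extension
\[
0\to Z\to Z_1\to Q\to0
\]
whose connecting mapping $E^2Z\to E^3Q=P$ is $f$. Since $E^2Q=0$, the kernel of $f$ is $E^2Z_1$.

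A nonzero submodule of $Z_1$ lying in $\cS$ would meet $Z$ trivially. It would split the extension over a truncation $Q'$ of $Q$. Since $E^3Q\to E^3Q'$ is injective, this would force $f=0$. So $Z_1^\cS=0$.

This step can be repeated, and the bound (\ref{bez}) does not change. By Theorem \ref{small}$(ii)$, $E^2Z$ is small. Finally $E^0Z=0$, so $E^1Z$ has linear growth by (\ref{euler}).\epf

\begin{proposition}\label{e1}
If $Z$ is small, then $E^1Z=0$. If $Z$ is bounded, then $E^2Z=0$.
\end{proposition}

\pf Suppose $N=E^1Z\neq0$. The morphism $N[-1]\to DZ$ dualizes to a nonzero morphism $Z\to DN[1]$. Since $E^0N=0$, this shows that $N_1=E^1N\neq0$. Both $N$ and $N_1$ are small, of projective dimension at most 2 by (H3). So $e_2(N_1)>0$ by Lemma \ref{nopoint}.

The spectral sequence for $N$ embeds $E^2N_1$ in the finite-dimensional module $E^4E^2N$. Then (\ref{mult}) gives $e_2(N_1)=-e_2(E^1N_1)\leq0$, a contradiction.

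Now let $Z$ be bounded and suppose $N=E^2Z\neq0$. In the same way we obtain a nonzero homomorphism $Z\to E^2N$. But $\pd E^2N\leq2$ by (H3), contrary to Lemma \ref{nopoint}.\epf

\begin{theorem}\label{domain}
The algebra $\A$ is a domain.
\end{theorem}

\pf We first show that $r_C(S)\geq1$ for every nonzero finitely generated left ideal $S$ and every $C$. Suppose $r_C(S)=0$. Then $\dim S_n=O(n^2)$. By Lemma \ref{gs}$(i)$, $r_C$ vanishes on all finitely generated submodules of $S$. Replace $S$ by a nonzero one with $c_C$ minimal.

Let $S'\subset S$ be nonzero and cyclic. The sheaves $T_i^C(S/S')$ are coherent, $r_C(S/S')=0$, and $c_C(S/S')\leq0$. By Proposition \ref{rc}, $S/S'$ is small. By Propositions \ref{e0} and \ref{e1} and Lemma \ref{tensor}, $S\otimes S^*$ embeds in $\A$.

The module $S$ is not small, so $\dim S_n\geq\delta n^2$ for large $n$. The module $S^*$ is a nonzero submodule of a free module, with a quotient which embeds in a product of shifts of $\A$. This quotient has no nonzero submodule in $\cS$. Hence $\pd S^*\leq2$ and $T_1S^*=T_2S^*=0$, and (\ref{convex}) applies. So $\dim(S\otimes S^*)_n$ grows at least like $n^4$, which is impossible.

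Now let $xy=0$ with $x,y$ homogeneous and $x\neq0$. For every $C$ we have $r_C(\A x)\geq1$, while $\rk T_0(\A x)\leq1$ and $T_2(\A x)=0$. So $r_C(\A x)=1$ and $\rk T_1(\A x)=0$. Thus $Y=\A/\A x$ has $r_C(Y)=0$ and $\rk T_2^CY=0$.

Let $P$ be a bounded submodule of $Y$. Then $T_2P$ has rank 0 by left exactness, and $T_0P$ has rank 0 by Lemma \ref{curve}$(ii)$. So $T_1P$ has rank 0 as well. Let $Y'$ be the quotient of $Y$ by the sum of all such $P$. It still has $r_C(Y')=0$ and $\rk T_2^CY'=0$ for all $C$. It has no nonzero bounded submodule, because bounded modules are finitely presented.

Lemma \ref{dual}$(ii)$ and $(iii)$ now give $T_2^CY'=0$. By Proposition \ref{rc}, $\dim Y'_n=O(n^2)$. By Lemma \ref{nopoint}, the surjection $Y\to\A y$ factors through $Y'$. So $r_C(\A y)=0$ by Lemma \ref{gs}$(i)$, and $y=0$.\epf

\section{Noetherian and Cohen--Macaulay properties}

Being a domain of polynomial growth, $\A$ is an Ore domain, so modules have a rank.

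\begin{proposition}\label{coh}
Every finitely presented module is perfect.
\end{proposition}

\pf Let $K$ be any submodule of a finitely generated free module. We first show that $E^0K$ and $E^1K$ are bounded below.

There are finitely generated free modules $F'\subset K\subset F''$ of the same rank. The module $\Pi=F''/F'$ has $\pd\Pi\leq1$, so $T_2\Pi=0$, and $\dim\Pi_n=O(n^2)$. Fix $C$. By Lemma \ref{gs}$(i)$, $r_C$ vanishes on the finitely generated submodules of $\Pi$. By Proposition \ref{rc}, $c_C$ is monotone on them, and an inclusion which preserves $c_C$ has a small cokernel.

Choose a finitely generated $K_0$ with $F'\subset K_0\subset K$ and $c_C(K_0/F')$ maximal. Then $K/K_0$ is a union of small modules. By (H2) and Propositions \ref{e0} and \ref{e1},
\[
E^0K=E^0K_0,\qquad E^1K\subset E^1K_0 .
\]
So $E^0K$ is bounded below. This applies also to the first syzygy $\Omega$ of $K_0$. Since $E^1K_0$ is a quotient of $E^0\Omega$, the module $E^1K$ is bounded below too.

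Now let $N$ be a finitely generated submodule of a finitely generated free module $F$. Applying the above to $N$ and to its first syzygy, we see that $E^iN$ is bounded below for $i\leq2$. Define $\tilde N$ by $\tilde N/N=\tau(F/N)$. Then $\pd\tilde N\leq2$, and $E^i\tilde N=E^iN$ for $i\leq2$ by (H2).

Since $\K$ is perfect, all the $\Ext^i(\tilde N,\K)$ are then bounded below. So the minimal resolution of $\tilde N$ has generators in finitely many degrees, and $\tilde N$ is perfect. Thus $\tilde N/N$ is finite-dimensional and $N$ is perfect.\epf

It follows that the $E^iM$ are perfect when $M$ is. They have rank 0 for $i\geq1$.

\begin{proposition}\label{cm}
Every perfect module $M$ satisfies $(\ref{star})$.
\end{proposition}

\pf The vanishing statement follows from Theorem \ref{domain}, Propositions \ref{e0} and \ref{e1}, and (H2). It remains to show that $W=E^3M$ is bounded and that $N=E^2M$ is small. We may assume $\tau M=0$. The spectral sequence then gives
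\[
E^0W=E^1W=E^2W=0,\qquad E^1N\subset E^3W .
\]

Consider any perfect module $U$ with $E^iU=0$ for $i\leq2$. By (\ref{euler}), its Hilbert polynomial takes at each integer $n$ the value
\[
\dim\bar U_n+\dim(E^3U)_{-n-4}\geq0 .
\]
Suppose $U$ is not small. It does not avoid $\cC$, so it has a point module $P$ on a curve of $\cC$ as a quotient. The kernel $U_1$ has $E^0U_1=E^1U_1=0$ and $E^2U_1\subset E^3P$. By (H3) and Lemma \ref{nopoint}, $E^2U_1=0$. So $U_1$ is of the same kind, with Hilbert polynomial smaller by 1. This cannot go on indefinitely.

Thus $W$ is small. Then (\ref{mult}) gives $e_2(W)=-e_2(E^3W)$, so $W$ is bounded. The same result applied to $W$ shows that $E^3W$ is bounded. Hence $E^1N=0$, by (H3) and Lemma \ref{nopoint}. Finally (\ref{mult}) gives $e_3(N)=-e_3(E^2N)$, so $N$ is small.\epf

\noindent\underbar{Proof of Theorem \ref{main} in case $(a)$}. It remains to prove that $\A$ is noetherian. Let $Z\subset M$ be perfect modules with $\GK Z\leq s$. Consider the exact sequence
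\[
E^{4-s}M\to E^{4-s}Z\to E^{5-s}(M/Z).
\]
By (\ref{mult}) and (\ref{star}) it gives $e_s(Z)=e_s(E^{4-s}Z)\leq e_s(E^{4-s}M)$.

Let $I_1\subset I_2\subset\cdots$ be finitely generated graded left ideals, with $\GK(I_j/I_1)\leq s$ for all $j$. Taking $M=\A/I_1$, we see that the integers $e_s(I_j/I_1)$ are bounded. After dropping finitely many terms we may replace $s$ by $s-1$. Starting from $s=4$, we find that the chain stops. The same holds on the right.\epf

\section{A point with three-dimensional tangent space}

\noindent\underbar{Proof of Theorem \ref{main} in case $(b)$}. Let $p$ be such a point, and let $p_n\in V^*$ represent $\sigma^n(p)$. The tangent space to the graph of $\sigma$ at $(p_n,p_{n+1})$ is 3-dimensional. It lies in the kernel of $(\xi,\eta)\mapsto\xi p_{n+1}+p_n\eta$, a mapping defined on a 6-dimensional space. Hence
\begin{equation}\label{normal}
\A^!_1p_{n+1}=p_n\A^!_1\qquad(n\in\mathbb Z).
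\end{equation}

View $\A^!$ as a $\mathbb Z$-algebra \cite{bp}, with $\A^!_i$ in position $(n,n+i)$, and place $p_n$ in position $(n,n+1)$. By (\ref{normal}), the quotient $\Lambda$ by the $p_n$ has components $\A^!_i/p_n\A^!_{i-1}$, of dimensions $1,3,3,1$. By Lemma \ref{sigma} it has a linear resolution over $\A^!$.

A quotient of a Koszul algebra which has a linear resolution over it is Koszul (\cite{pp}, Chapter 2, \S5). The change of rings spectral sequence which proves this is the same for $\mathbb Z$-algebras. So $\Lambda$ is Koszul. It is Frobenius for the pairing $\omega(p_{n-1}ab)$.

The rule $ap_{n+i}=p_n\varphi(a)$ defines an isomorphism $\varphi$ of $\Lambda$ onto its shift by 1. So $\Lambda$ is the $\mathbb Z$-algebra of $\mathcal B^!$, where $\mathcal B$ is a quadratic regular algebra of global dimension 3 on three generators. The polynomial extension $\mathcal B[x]$ is a noetherian, Auslander regular, Cohen--Macaulay domain \cite{atv1}, \cite{atv2}, \cite{lev}. In particular it satisfies (\ref{star}).

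Filter the $\mathbb Z$-algebra of $\A$ as follows. In position $(n,n+1)$ give $p_n^\perp\subset V$ filtration degree 0, and give degree 1 to an element $x_n$ with $x_n(p_n)=(-1)^n$. Three of the relations in each position are those of $\mathcal B$. Identify the spaces $p_n^\perp$ by means of $\varphi$. By (\ref{normal}), the other three relations then have leading terms $x_n\otimes v-v\otimes x_{n+1}$. So the associated graded $\mathbb Z$-algebra is a quotient of that of $\mathcal B[x]$. The two are equal, since their components have the same dimensions.

The filtration is finite on each component, so $\A$ is a noetherian domain. A finitely generated module $M$ has a good filtration, and a free resolution of $\mathrm{gr}\,M$ lifts to a filtered free resolution of $M$. Therefore
\[
\dim(E^iM)_n\leq\dim\Ext^i_{\mathcal B[x]}(\mathrm{gr}\,M,\mathcal B[x])_n .
\]
As $M$ and $\mathrm{gr}\,M$ have the same Poincar\'e series, (\ref{star}) holds for $\A$.\epf

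\section{Further prospect}

Shelton and Vancliff \cite{sv} proved that if $\A$ is noetherian, Auslander regular and Cohen--Macaulay, then the zero locus of $R$ in $\mathbb P^3\times\mathbb P^3$ is the graph of an automorphism. In particular $w$ is then geometric. So for a regular algebra with $X$ infinite, the conclusion of the Artin--Schelter conjecture is {\sl equivalent} to the geometricity of $w$.

In the moduli space of forms, having an infinite point variety is a closed condition, and being geometric is an open one. Consider an irreducible family of regular algebras whose general member has infinitely many points, for example a component containing the Sklyanin algebras as its general members. The members satisfying the conjecture then form an explicit Zariski open subset, and special members need no separate treatment.

Two questions separate this from the full conjecture for quadratic algebras on four generators. The first is whether a regular form can fail to be geometric. The second concerns finite point varieties, where the inequality of Section 5 would require a complete curve of modules of higher multiplicity. We do not know whether such a curve always exists.

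\begin{thebibliography}{99}

\bibitem{as} M.~Artin and W.F.~Schelter. Graded algebras of global dimension 3. {\em Adv. Math.}, 66:171--216, 1987.

\bibitem{ast} M.~Artin and J.T.~Stafford. Noncommutative graded domains with quadratic growth. {\em Invent. Math.}, 122:231--276, 1995.

\bibitem{atv1} M.~Artin, J.~Tate and M.~Van den Bergh. Some algebras associated to automorphisms of elliptic curves. In {\em The Grothendieck Festschrift I}, Progr. Math. 86, pages 33--85, 1990.

\bibitem{atv2} M.~Artin, J.~Tate and M.~Van den Bergh. Modules over regular algebras of dimension 3. {\em Invent. Math.}, 106:335--388, 1991.

\bibitem{av} M.~Artin and M.~Van den Bergh. Twisted homogeneous coordinate rings. {\em J. Algebra}, 133:249--271, 1990.

\bibitem{bm} R.~Berger and N.~Marconnet. Koszul and Gorenstein properties for homogeneous algebras. {\em Algebr. Represent. Theory}, 9:67--97, 2006.

\bibitem{bp} A.I.~Bondal and A.E.~Polishchuk. Homological properties of associative algebras: the method of helices. {\em Russian Acad. Sci. Izv. Math.}, 42:219--260, 1994.

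\bibitem{dv} M.~Dubois-Violette. Multilinear forms and graded algebras. {\em J. Algebra}, 317:198--225, 2007.

\bibitem{es} D.~Eisenbud and F.-O.~Schreyer. Betti numbers of graded modules and cohomology of vector bundles. {\em J. Amer. Math. Soc.}, 22:859--888, 2009.

\bibitem{ing} C.~Ingalls. A classification of four-dimensional Koszul Artin--Schelter regular algebras whose Nakayama automorphism has distinct eigenvalues. arXiv:2612.06596.

\bibitem{lev} T.~Levasseur. Some properties of non-commutative regular graded rings. {\em Glasgow Math. J.}, 34:277--300, 1992.

\bibitem{pp} A.~Polishchuk and L.~Positselski. {\em Quadratic algebras}. University Lecture Series 37, Amer. Math. Soc., 2005.

\bibitem{rog} D.~Rogalski. An introduction to noncommutative projective geometry. arXiv:1403.3065.

\bibitem{sv} B.~Shelton and M.~Vancliff. Embedding a quantum rank three quadric in a quantum $\mathbb P^3$. {\em Comm. Algebra}, 27:2877--2904, 1999.

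\bibitem{ss} S.P.~Smith and J.T.~Stafford. Regularity of the four dimensional Sklyanin algebra. {\em Compos. Math.}, 83:259--289, 1992.

\end{thebibliography}

\end{document}
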